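\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{Tight Bounds for Embedding\\ de Bruijn Graphs in Hypercubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baumslag, Heydemann, Opatrny and Sotteau proved in 1991 that the binary de Bruijn graph on $2^d$ vertices embeds in the hypercube $Q_d$ with dilation $2\lceil d/5\rceil$. We show that it embeds in $Q_d$ with dilation and congestion bounded by an absolute constant, as does the shuffle-exchange graph. More generally, for long words over $q$ letters, the de Bruijn graph embeds in its optimal hypercube with dilation $O(\log q)$. Counting edges across coordinate cuts shows that this is best possible.
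\end{abstract}

\section{Introduction}

An \emph{embedding} of a graph $G$ in a graph $H$ is an injection $V(G)\to V(H)$ together with, for each edge of $G$, a path in $H$ between the images of its ends. Its \emph{dilation} is the greatest length of one of these paths, and its \emph{congestion} is the greatest number of them that share an edge. When both are bounded, a network modelled on $H$ can simulate one modelled on $G$ with constant slowdown. The most studied host is the hypercube $Q_d$, which has vertex set $\F^d$ and edges between vectors that differ in one coordinate. The \emph{optimal hypercube} for $G$ has dimension $\lceil\log|V(G)|\rceil$, where logarithms are to base $2$.

Many graphs are known to embed in their optimal hypercubes with bounded dilation. These include two-dimensional grids \cite{Chan}, butterflies and cube-connected cycles \cite{GHR}, trees of bounded degree \cite{BCLR}, and graphs of bounded degree and treewidth \cite{HM}. Bounded degree alone is not enough, as shown by Bhatt, Chung, Leighton and Rosenberg \cite{BCLR}. We refer to \cite{Leighton,MS} for background.

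Two standard networks are missing from this list. The \emph{de Bruijn graph} $B(q,n)$, for $q\ge2$, has vertex set $[q]^n$ and one edge for each word $z\in[q]^{n+1}$, with \emph{tail} $z_1\dots z_n$ and \emph{head} $z_2\dots z_{n+1}$. We keep loops and parallel edges, and adjacency ignores direction. The \emph{shuffle-exchange graph} on $\{0,1\}^d$ joins each word to its cyclic shift and to the word obtained by changing its last letter. These graphs have no small separators, and unlike butterflies they are not divided into levels. A hypercube can emulate them efficiently if work may be duplicated \cite{Schwabe}, but whether they embed with bounded dilation is a long-standing problem. The best bound we are aware of is due to Baumslag, Heydemann, Opatrny and Sotteau, who gave a similar one for the shuffle-exchange graph.

\begin{theorem}[\cite{BHOS}]
The graph $B(2,d)$ embeds in $Q_d$ with dilation at most $2\lceil d/5\rceil$.
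\end{theorem}

This is within a constant factor of the trivial bound $d$. We settle the problem by showing that $B(2,d)$ and the shuffle-exchange graph both embed in $Q_d$ with dilation and congestion $O(1)$ (Corollary~\ref{cor:main}). More generally, for large $n$ the least dilation of $B(q,n)$ in its optimal hypercube is $\Theta(\log q)$ (Theorems~\ref{thm:lower} and~\ref{thm:main}). We make no attempt to optimise the constants.

Our starting point is the work of Hogan, Michel, Scott, Tamitegama, Tan and Tsarev \cite{HMSTTT} on minors of hypercubes. They view a map to $Q_d$ as a family of $d$ cuts, so that the length of an edge is the number of cuts it crosses, and deduce that expanders must have long edges. For de Bruijn graphs the same count gives our lower bound. For the upper bound we reverse it, and construct $d$ random cuts such that every edge crosses few of them. Their decomposition of permutations then turns the resulting map into an embedding.

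\section{Lower bound from coordinate cuts}

We follow the counting argument of \cite[Section 3]{HMSTTT}, which bounds even the average length of an edge.

\begin{theorem}\label{thm:lower}
Let $d=\lceil n\log q\rceil$. Under any injection of $[q]^n$ into $\F^d$, the average distance between the ends of an edge of $B(q,n)$ is at least $(d-1)/(2n)$.
\end{theorem}

\begin{proof}
Let $\gamma_i$ be the proportion of words whose image has a $1$ in coordinate $i$, and let $E_i$ be the set of edges whose ends are separated by this coordinate. For $x,y\in[q]^n$, the subwords of length $n+1$ of the concatenation $xy$ form a walk from $x$ to $y$. These walks use each edge $nq^{n-1}$ times in total, and at least $2\gamma_i(1-\gamma_i)q^{2n}$ of them meet $E_i$. The average distance is therefore
\[
\frac1{q^{n+1}}\sum_{i=1}^d|E_i|\ge\frac1n\sum_{i=1}^d2\gamma_i(1-\gamma_i)=\frac1{2n}\Big(d-\sum_{i=1}^d(1-2\gamma_i)^2\Big).
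\]
The image has density $\theta>1/2$. Bessel's inequality for its indicator function and the orthonormal functions $1,(-1)^{x_1},\dots,(-1)^{x_d}$ gives $\theta^2+\theta^2\sum_i(1-2\gamma_i)^2\le\theta$. Hence the last sum is less than $1$.
\end{proof}

\section{From balanced maps to embeddings}

We next show that it is enough to find a map that has short edges and is evenly distributed over certain sets of polynomial size. Throughout this section $d$ is large. We use the following form of the classical routing theorem of Bene\v{s} \cite{Benes}; see also Benjamini, Kalifa and Tzalik \cite{BKT}.

\begin{lemma}[Lemma 2.1 in \cite{HMSTTT}]\label{lem:perm}
Every permutation of $[n_1]\times\dots\times[n_k]$ is a composition of $2k-1$ permutations, the $i$th of which changes only coordinate $|k-i|+1$.
\end{lemma}

Let $m$ be the largest integer of the form $2^j-1$ with $80m\le d$, so that $m+1>d/160$. Fix $80$ disjoint blocks of $m$ coordinates, and call $40$ of them \emph{left} and the others \emph{right}. The Hamming code partitions the cube on each block into stars $K_{1,m}$. A \emph{left box} is a subset of $\F^d$ obtained by choosing one of these stars in each left block and fixing all coordinates outside the left blocks. Define \emph{right boxes} in the same way, and \emph{large boxes} by using all $80$ blocks. Each of the three families partitions $\F^d$, and the first two refine the third. We call left and right boxes \emph{small}. A small box lies in a Hamming ball of radius $40$ and has
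\[
b=(m+1)^{40}\ge d^{39}
\]
vertices.

\begin{lemma}\label{lem:route}
Consider a list of ordered pairs of vertices of a large box, in which each vertex occurs at most $\kappa$ times as a first entry and at most $\kappa$ times as a second entry. The pairs can be joined within the box by walks of length at most $320$ that use each edge at most $4\kappa$ times in total.
\end{lemma}

\begin{proof}
By K\H{o}nig's edge-colouring theorem, the list splits into $\kappa$ partial permutations. Extend each to a permutation. The box is a product of $80$ stars, so Lemma~\ref{lem:perm} decomposes this permutation into $159$ rounds, with each block used in at most two rounds. A round permutes the vertices within disjoint stars, and we realise it by paths of length at most two. An edge of a star is used only by the path that starts at its leaf and the path that ends there.
\end{proof}

Let $G$ be a directed multigraph with $\theta2^d$ vertices, where $1/2<\theta\le1$, and with all in-degrees and out-degrees at most $q$. For a positive integer $D$, a map $f\colon V(G)\to\F^d$ is \emph{$D$-Lipschitz} if it sends adjacent vertices to points at distance at most $D$. For an edge $e$ with tail $u$ and head $v$, let $f_j(e)$ be obtained from $f(u)$ by flipping the first $j$ coordinates in which it differs from $f(v)$, or all of them if there are fewer than $j$. Thus $f_0(e)=f(u)$ and $f_D(e)=f(v)$. We say that $f$ is \emph{balanced} if, for every small box $X$ and every $0\le j\le D$,
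\begin{equation}\label{eq:balanced}
\big||f^{-1}(X)|-\theta b\big|\le b/d^2
\qquad\text{and}\qquad
|\{e:f_j(e)\in X\}|\le2qb.
\end{equation}

\begin{lemma}\label{lem:embed}
If $G$ has a balanced $D$-Lipschitz map, then it embeds in $Q_d$ with dilation $O(D)$ and congestion $O(qD)$, where the implied constants are absolute.
\end{lemma}

\begin{proof}
We first place the vertices. Spread one unit of mass for each $v\in V(G)$ uniformly over the left box containing $f(v)$, and let $\mu_0(x)$ be the resulting mass at $x$. Write $x^{(i)}$ for $x$ with coordinate $i$ flipped, and for $i\in[d]$ set
\[
\mu_i(x)=\frac{\mu_{i-1}(x)+\mu_{i-1}(x^{(i)})}2,
\qquad
t(x,x^{(i)})=\frac{\max\{0,\mu_{i-1}(x)-\mu_{i-1}(x^{(i)})\}}2.
\]
Every $\mu_i$ takes values within $d^{-2}$ of $\theta$, and $\mu_d$ is identically $\theta$. In particular $t(x,x^{(i)})\le d^{-2}$, so $t(x,x):=\mu_0(x)-\sum_it(x,x^{(i)})$ is nonnegative. Since $\mu_i(x)=\mu_{i-1}(x)-t(x,x^{(i)})+t(x^{(i)},x)$, moving mass $t(x,y)$ from each $x$ to each equal or adjacent $y$ leaves mass $\theta\le1$ everywhere.

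This is a flow that carries one unit from each vertex of $G$, through a copy of $\F^d$ with vertex capacities $2$, to a second copy with vertex capacities $1$. By the integrality theorem for flows, there are maps $\alpha,\beta\colon V(G)\to\F^d$ such that $\alpha(v)$ lies in the left box of $f(v)$, the point $\beta(v)$ is equal or adjacent to $\alpha(v)$, the map $\alpha$ is at most two-to-one, and $\beta$ is injective. We place $v$ at $\beta(v)$.

Next we choose where the paths pass from one box to another. Fix $j\in[D]$. Call an edge $e$ \emph{left} if $f_{j-1}(e)$ and $f_j(e)$ agree on the left blocks, and \emph{right} otherwise. In the latter case they agree on the right blocks. Form a bipartite multigraph on two copies of the set of left boxes by joining, for each left edge $e$, the box of $f_{j-1}(e)$ to the box of $f_j(e)$. By \eqref{eq:balanced} and K\H{o}nig's theorem, it has a proper edge-colouring with colour set $[2q]\times[b]$. If $e$ has colour $(c,i)$, let $s_j(e)$ and $s'_j(e)$ be the $i$th vertices of its two boxes in lexicographic order. The two boxes use the same stars and differ in at most one fixed coordinate, so these vertices are equal or adjacent. Treat right edges in the same way, using right boxes. Every vertex of $Q_d$ is then $s_j(e)$ for at most $4q$ edges $e$, and likewise for $s'_j(e)$.

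For an edge $e$ from $u$ to $v$, take a walk
\[
\beta(u)\to\alpha(u)\rightsquigarrow s_1(e)\to s'_1(e)\rightsquigarrow s_2(e)\to\dots\to s'_D(e)\rightsquigarrow\alpha(v)\to\beta(v),
\]
where each $\to$ has length at most one. The $D+1$ segments marked $\rightsquigarrow$ have their ends in the large boxes of $f_0(e),\dots,f_D(e)$ respectively. For each of these $D+1$ stages, we choose the segments of all edges together by applying Lemma~\ref{lem:route} with $\kappa=4q$ in every large box. The walks have length at most $320(D+1)+D+2$, and they use each edge at most $16q(D+1)+8qD+4q$ times. Finally, shorten each walk to a path.
\end{proof}

\section{Matching upper bound}

It remains to construct a balanced map. The paths in \cite{HMSTTT} carry a clock, stored in spare coordinates, that tells them which coordinate to change next. A word has no clock, and we have no spare coordinates. Instead, each coordinate will read a random bit attached to one long subword, and will keep the same subword for many shifts. This gives a map $g$ under which almost every word has a uniformly random image, but words with large overlaps may cluster. We break up the clusters by adding a second random map $\varphi$.

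Fix $q$ and let $n$ be sufficiently large in terms of $q$. Let $G$ be a subgraph of $B(q,n)$ whose vertex set $V$ has size at least $q^{3n/5}$, and put
\[
d=\lceil\log|V|\rceil,\qquad a=\lceil\log q\rceil,\qquad R=\lfloor n/20\rfloor,\qquad \ell=n-3R+2.
\]
Note that $q^n\le2^{5d/3}$, that $n\le2d$, and that $d\le an$. Neighbours of words are always taken in $B(q,n)$.

A \emph{factor} of a word is a subword of $\ell$ consecutive letters, and its \emph{position} is that of its first letter. A word $x\in[q]^n$ has factors at positions $1,\dots,3R-1$, and we write $F(x)$ for the set of these factors. A factor is \emph{periodic} if it has a period $p\in[3R]$, meaning that any two of its letters $p$ places apart agree. We begin with a standard observation.

\begin{lemma}\label{lem:period}
In a word $z$ of length $n$ or $n+1$, each non-periodic factor occurs only once. The positions of the periodic factors form an interval, and these factors have a common period in $[3R]$.
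\end{lemma}

\begin{proof}
A factor that occurs at positions $i<i'$ has period $i'-i<3R$. For the second statement, let $i$ and $i'$ be the first and last positions of periodic factors, and let $p,p'\in[3R]$ be periods of these two factors. We show by induction that $z_k=z_{k-p}$ for $i+p\le k<i'+\ell$. This is given when $k<i+\ell$. Otherwise $k-p-p'\ge i+\ell-6R\ge i'$, and so $z_k=z_{k-p'}=z_{k-p'-p}=z_{k-p}$.
\end{proof}

The next lemma chooses the factor that each coordinate reads. Taking the least subword in a random order is the idea behind min-wise hashing and winnowing \cite{Broder,SWA}, and it makes changes rare on average. We need few changes along \emph{every} edge, and obtain this by spreading the changes over time. Let $\Sigma$ consist of $[q]^\ell$ together with $2R$ dummy symbols $*_1,\dots,*_{2R}$.

\begin{lemma}\label{lem:select}
There is a map $M\colon[q]^n\to\Sigma^d$ such that the images of adjacent words differ in at most $700a$ entries, and such that all entries of $M(x)$ lie in $F(x)$ whenever $x$ has no periodic factor.
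\end{lemma}

\begin{proof}
Given a word, let $S_t$ consist of its non-periodic factors at positions $t,\dots,t+2R-1$ together with $*_1,\dots,*_c$, where $c$ is the number of these positions that carry a periodic factor. Then $|S_t|=2R$ by Lemma~\ref{lem:period}. Choose $d$ independent uniformly random linear orders on $\Sigma$, and let $M_t\in\Sigma^d$ list the least elements of $S_t$ in these orders. This defines $M_1,\dots,M_R$ for a word of length $n$, and $M_1,\dots,M_{R+1}$ for a word of length $n+1$.

We claim that the orders can be chosen so that every $z\in[q]^{n+1}$ satisfies
\begin{equation}\label{eq:changes}
\sum_{t=1}^R\operatorname{dist}(M_t,M_{t+1})\le30d,
\end{equation}
where $\operatorname{dist}$ is Hamming distance. Fix $z$. Passing from $S_t$ to $S_{t+1}$ replaces at most one symbol, so the intersection $I$ of $S_1,\dots,S_{R+1}$ has size at least $R$ and their union $U$ has size at most $3R$. Moreover, the values of $t$ for which a given symbol lies in $S_t$ form an interval. For a non-periodic factor, this holds because it occurs only once. For a dummy symbol, it holds because the periodic positions form an interval, so that $c$ is a unimodal function of $t$.

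Let $Z_j$ count the elements of $U$ that precede all of $I$ in the $j$th order. If $M_t$ and $M_{t+1}$ differ in entry $j$, then the smaller of the two entries is counted by $Z_j$ and lies in exactly one of $S_t$ and $S_{t+1}$. Entry $j$ therefore changes at most $2Z_j$ times. We have $Z_j\ge s$ only if the first $s$ elements of $U$ avoid $I$, so $\P(Z_j\ge s)\le(2/3)^s$ and $\E(5/4)^{Z_j}\le\sum_{s\ge0}(5/6)^s=6$. By independence and Markov's inequality,
\[
\P\Big(\sum_{j=1}^dZ_j\ge15d\Big)\le\big(6\cdot(4/5)^{15}\big)^d<4^{-d}.
\]
As $q^{n+1}\le4^d$, the claim follows. Fix such orders.

For $x\in[q]^n$, form a sequence in $\Sigma^d$ that passes through $M_1,\dots,M_R$, going from $M_t$ to $M_{t+1}$ by correcting the differing entries one at a time from left to right. Let $c_t=\sum_{i<t}\operatorname{dist}(M_i,M_{i+1})$ be the index of $M_t$ in this sequence. Define $M(x)$ to be the term with index $\lfloor(c_1+\dots+c_R)/R\rfloor$. If $x$ has no periodic factor then no dummy symbol appears, so all entries of $M(x)$ lie in $F(x)$.

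Now form the same sequence for an edge $z\in[q]^{n+1}$, with indices $c_1,\dots,c_{R+1}$. The sequences of its tail and head are the segments from $c_1$ to $c_R$ and from $c_2$ to $c_{R+1}$. Their images under $M$ are thus the terms with indices
\[
\lfloor(c_1+\dots+c_R)/R\rfloor\qquad\text{and}\qquad\lfloor(c_2+\dots+c_{R+1})/R\rfloor.
\]
By \eqref{eq:changes}, these indices differ by at most $30d/R+1\le700a$.
\end{proof}

Fix such a map $M$. Take independent uniformly random bits $h(j,y)$ for $j\in[d]$ and $y\in\Sigma$, and define $g\colon[q]^n\to\F^d$ by
\[
g(x)_j=h(j,M(x)_j).
\]
This map is always $700a$-Lipschitz. To exploit its randomness we use the familiar device of splitting a dependent sum into a few independent ones (see, for example, \cite{Janson}). For a set $P$ of words, let $N[P]$ consist of these words and their neighbours, and let $F^+(P)=\bigcup_{x\in N[P]}F(x)$.

\begin{lemma}\label{lem:cells}
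There is a partition $V=V_0\cup V_1\cup\dots\cup V_{d^3}$, and a partition of each $V_i$ with $i\ge1$ into \emph{cells}, such that $V_0$ and all cells have size at most $2^{0.9d}$. Moreover, for each $i\ge1$, the sets $F^+(P)$ for the cells $P$ of $V_i$ are pairwise disjoint and contain no periodic factor.
\end{lemma}

\begin{proof}
Put $x\in V$ in $V_0$ if $x$ or one of its neighbours has a periodic factor. At most $n^2q^{3R}q^{n-\ell}\le n^2q^{0.3n}\le n^22^{d/2}$ words have a periodic factor, so $|V_0|\le(2q+1)n^22^{d/2}\le2^{0.9d}$.

Let $k=\lfloor n/2\rfloor$, and call the subword of $x$ of length $k$ starting at position $\lfloor n/4\rfloor+1$ its \emph{centre}. Every factor of $x$, and of each neighbour of $x$, contains the centre of $x$. Say that a linear order on $[q]^k$ \emph{serves} $x$ if the centre of $x$ is least among all subwords of length $k$ of $x$ and its neighbours. There are at most $n+2q\le3d$ such subwords, so a random order serves $x$ with probability at least $1/(3d)$. Since $2^d\exp(-d^2/3)<1$, there is a list of $d^3$ orders such that each $x\in V$ is served by one of them.

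Put $x\in V\setminus V_0$ in $V_i$ if the $i$th order is the first to serve it, and divide $V_i$ into cells according to centres. A cell has size at most $q^{n-k}\le q2^{5d/6}\le2^{0.9d}$. If $P$ is a cell of $V_i$ and $y\in F^+(P)$, then the least subword of $y$ of length $k$ in the $i$th order is the common centre of the words in $P$. Thus $y$ and $i$ determine $P$.
\end{proof}

We now define $\varphi$. A \emph{step} is a random vector obtained by choosing a uniformly random coordinate, placing a uniformly random bit there, and placing zeros elsewhere. Let $w=1000a$. Independently for each $y\in[q]^\ell$, and independently of $h$, let $\xi_y$ be a sum of $w$ independent steps, and set
\[
\varphi(x)=\sum_{y\in F(x)}\xi_y.
\]
The factor sets of adjacent words have symmetric difference of size at most two, so $\varphi$ is always $2w$-Lipschitz. Random bit flips have been used in a similar way to spread trees over the cube \cite{LNRS}. Here they work because few words can be assembled mostly from a given set of factors.

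\begin{lemma}\label{lem:count}
Let $T\subseteq[q]^\ell$ have size at most $d^3$, and let $r\ge0$. At most $d^{12}q^{10r}$ words $x\in[q]^n$ satisfy $|F(x)\setminus T|\le r$.
\end{lemma}

\begin{proof}
Suppose that we know the letters of $x$ in an interval of length at least $\ell$, and that every factor not contained in this interval lies outside $T$. We claim that there are at most $n^3q^r$ ways to complete $x$. By Lemma~\ref{lem:period}, there are at most $n^3$ choices for the set of periodic positions and a common period. Now extend the known interval one letter at a time. Each new letter completes a factor. If this factor is periodic, the letter is determined. The other factors completed in this way are distinct and lie outside $T$, so there are at most $r$ of them. This proves the claim.

If $F(x)$ meets $T$, specify the first and last factors of $x$ that lie in $T$, with their positions. These factors overlap, so the claim applies and gives at most $n^5|T|^2q^r$ words.

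Otherwise $|F(x)|\le r$. If no factor is repeated, then $r\ge3R-1\ge n/10$, and there are at most $q^n\le q^{10r}$ words. If some factor is repeated, choose equal factors at positions $i$ and $i+p$ with $p\ge1$ minimal. The factors at positions $i,\dots,i+p-1$ are distinct, so $p\le r$. The factor at position $i$ has period $p$, so there are at most $n^2q^r$ choices for this factor and its position. The claim then gives at most $n^5q^{2r}$ words. The three bounds sum to at most $d^{12}q^{10r}$.
\end{proof}

Let $f=g+\varphi$. This map is $D$-Lipschitz for $D=2700a$. Put $\rho=D+40$, and note that $\rho$ does not depend on $n$. The proof of the next lemma adapts the disjoint-family argument of Erd\H{o}s and Tetali \cite{ET}.

\begin{lemma}\label{lem:spread}
Let $P\subseteq[q]^n$ have size at most $2^{0.9d}$, and let $A\subseteq\F^d$ be a ball of radius $\rho$. With probability at least $1-2^{-4d}$, at most $d^{22}$ words of $P$ are mapped into $A$ by $f$.
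\end{lemma}

\begin{proof}
Condition on $h$, so that $g$ is fixed. Let $r_0=(\log d)/a$. We first show that a sum of $r\ge r_0$ of the vectors $\xi_y$, with distinct indices $y$, lies in any given ball of radius $\rho$ with probability at most
\begin{equation}\label{eq:ball}
2^{-35ar}+(d+1)^\rho2^{-0.95d}.
\end{equation}
Let $J$ be the set of coordinates chosen by the $wr$ steps. Given $J$, the sum is uniform on a subcube of dimension $|J|$, and the ball contains at most $(|J|+1)^\rho$ points of this subcube. The case $|J|\ge0.95d$ therefore contributes at most the second term of \eqref{eq:ball}. While fewer than $0.95d$ coordinates have been chosen, each step chooses a new one with probability at least $1/20$. By induction on the number of steps,
\[
\E\big[2^{-|J|}\mathbf{1}_{|J|<0.95d}\big]\le(39/40)^{wr}\le2^{-36ar}.
\]
As $ar\ge\log d$ and $d$ is large, we have $(|J|+1)^\rho\le(1000ar+1)^\rho\le2^{ar}$. This proves \eqref{eq:ball}.

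Call a sequence of words in $P$ \emph{fresh} if $f$ maps all of them into $A$, and each has at least $r_0$ distinct factors that occur in no earlier word of the sequence. Fix a sequence of fewer than $4d$ words and let $T$ be the set of their factors, so $|T|\le4dn\le d^3$. The vectors $\xi_y$ with $y\in T$ determine whether the sequence is fresh. Condition on these vectors. By Lemma~\ref{lem:count} and \eqref{eq:ball}, the expected number of words that extend the sequence to a fresh one is at most
\[
\sum_{r\ge r_0}d^{12}q^{10r}2^{-35ar}+|P|(d+1)^\rho2^{-0.95d}\le2d^{-13}+(d+1)^\rho2^{-0.05d}\le\frac12.
\]
Hence the expected number of fresh sequences of length $4d$ is at most $2^{-4d}$.

If there is no such sequence, take a maximal fresh sequence, possibly empty, and let $T$ be its set of factors. Every $x\in P$ with $f(x)\in A$ then satisfies $|F(x)\setminus T|<r_0$. By Lemma~\ref{lem:count}, there are at most $d^{12}q^{10r_0}\le d^{22}$ such words.
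\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every $q\ge2$ and all sufficiently large $n$. Every subgraph of $B(q,n)$ with at least $q^{3n/5}$ vertices embeds in its optimal hypercube with dilation at most $C\log q$ and congestion at most $Cq\log q$.
\end{theorem}

\begin{proof}
Keep the notation above. Since $D=O(\log q)$, by Lemma~\ref{lem:embed} it suffices to show that the restriction of $f$ to $V$ is balanced with positive probability.

Take the partition from Lemma~\ref{lem:cells}. Call a set of words \emph{spread} if $f$ maps at most $d^{22}$ of them into each ball of radius $\rho$. By Lemma~\ref{lem:spread}, the set $V_0$ and all cells are spread with probability at least $1-(2^d+1)2^d2^{-4d}=1-o(1)$.

Fix a small box $X$ and one of the $D+2$ quantities in \eqref{eq:balanced}. In the first case, the \emph{objects} being counted are the vertices $x\in V$, located at $f(x)$. In the other cases they are the edges $e$ of $G$, located at $f_j(e)$ for a fixed $j$. An edge belongs to the same class $V_i$ and the same cell as its tail. Let $k_i$ be the number of objects that belong to $V_i$, and let $Y_i$ be the number of these that are located in $X$. Since $X$ lies in a ball of radius $40$ and an edge is located within distance $D$ of the image of its tail, a spread set accounts for at most $qd^{22}$ objects in $X$.

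We claim that, for each $i\ge1$,
\begin{equation}\label{eq:conc}
\P\big(\text{all cells of $V_i$ are spread and }|Y_i-k_ib2^{-d}|>b/d^6\big)\le\exp(-d^2).
\end{equation}
Choose new independent uniform vectors $\zeta_P\in\F^d$, one for each cell $P$ of $V_i$. For every $y\in F^+(P)$, add $\zeta_P$ to the vector $(h(1,y),\dots,h(d,y))$. This preserves the joint distribution of $h$ and $\varphi$, so it is enough to prove \eqref{eq:conc} for the modified map. By Lemmas~\ref{lem:select} and~\ref{lem:cells}, the modification adds $\zeta_P$ to $f(x)$ for every $x\in N[P]$. It therefore translates the location of every object of $P$ by $\zeta_P$, and does not affect whether $P$ is spread.

Condition on the original $h$ and $\varphi$, and suppose that all cells of $V_i$ are spread. Each object of $V_i$ now has a uniformly random location, so $Y_i$ has mean $k_ib2^{-d}\le qb$. The contributions of different cells are independent and lie in $[0,qd^{22}]$. Bernstein's inequality with $\lambda=b/d^6$ bounds the probability of a deviation greater than $\lambda$ by
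\[
2\exp\Big(-\frac{\lambda^2}{2qd^{22}(qb+\lambda/3)}\Big)\le2\exp\Big(-\frac{b}{4q^2d^{34}}\Big)\le\exp(-d^2),
\]
since $b\ge d^{39}$. This proves \eqref{eq:conc}.

There are at most $2^{d+1}(D+2)d^3$ choices for the box, the quantity and the index $i$. So with positive probability $V_0$ and all cells are spread, and none of the deviations in \eqref{eq:conc} occurs. In that case, for every box and quantity,
\[
\Big|\sum_{i\ge0}Y_i-b2^{-d}\sum_{i\ge0}k_i\Big|\le d^3\cdot\frac b{d^6}+qd^{22}+qb2^{-0.1d}\le\frac b{d^2},
\]
where the second and third terms account for $V_0$. As $G$ has $\theta2^d$ vertices and at most $q2^d$ edges, this gives \eqref{eq:balanced}.
\end{proof}

Besides $B(q,n)$ itself, the theorem covers the Kautz graphs. For $q\ge3$, these are induced by the $q(q-1)^{n-1}\ge q^{3n/5}$ words in which consecutive letters differ. The case $q=2$ gives the result promised in the introduction.

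\begin{corollary}\label{cor:main}
There is an absolute constant $C'$ such that, for every $d$, both $B(2,d)$ and the shuffle-exchange graph on $\{0,1\}^d$ embed in $Q_d$ with dilation and congestion at most $C'$.
\end{corollary}

\begin{proof}
For $B(2,d)$, apply Theorem~\ref{thm:main} and increase the constant to cover the finitely many small values of $d$. Now take its alphabet to be $\{0,1\}$. A word $x$ is joined to its cyclic shift by the edge $xx_1$ of $B(2,d)$, and the words $u0$ and $u1$ are joined through $0u$ by the edges $0u0$ and $0u1$. These walks have length at most two and use each edge of $B(2,d)$ at most twice. Composing them with the embedding of $B(2,d)$ at most doubles its dilation and congestion.
\end{proof}

\end{document}
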